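# Rare active loops and the equilibrium dynamics of a pinned line in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how far a point on a line in a planar random potential moves in a time $t$ at equilibrium. For the lattice dynamics of Eriksson, Kinaret and Mikheev with log-gamma disorder, we prove that the center of a line of length $L$ moves farther than $r$ with probability $r^{-1/2}$, up to a cutoff at $r=\min\{(\ln t)^2,L^{2/3}\}$. The mean square displacement is therefore $\min\{(\ln t)^3,L\}$. These estimates hold up to powers of $\ln L$, and assume neither a scaling form for the barriers nor independence of the loops. They replace the fourth power of $\ln t$ given by the loop model with the third.

---

On long time scales a glass in equilibrium moves by hopping between valleys of its free energy. The size of the resulting fluctuations depends on how often two distant valleys are populated at once, and on the height of the barrier between them. Droplet theory assigns a power law to each [1]. These laws are hard to test, because the accessible length grows only as a power of $\ln t$.

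For an elastic line in a planar random potential, two valleys differ by a loop. A loop of length $\ell$ has width $\ell^{2/3}$, and its arms differ in free energy by about $\ell^{1/3}$ [2]. Eriksson, Kinaret and Mikheev (EKM) [3] treated the loops as independent two-state systems with barriers of order $\ell^{1/3}$ [4]. When the spread of the barriers is neglected, their result for the mean square displacement of the center of the line reads
$$\frac{\delta h^2(t)}{\delta h^2(\infty)}=1-\int_0^1 4u^3\exp\!\big(-\overline\Gamma t\,e^{-u\beta\Delta_0}\big)\,du\simeq\Big(\frac{\ln\overline\Gamma t}{\beta\Delta_0}\Big)^4. \tag{1}$$
Here $\overline\Gamma$ is an attempt rate, $\Delta_0\propto L^{1/3}$, and the last form holds for $1\ll\ln\overline\Gamma t\ll\beta\Delta_0$. They took $\delta h^2(\infty)\propto L^{4/3}$.

Droplet theory suggests a different answer. Fisher and Huse [1] and Hwa and Fisher [5] argued that a loop is thermally active only with probability $\ell^{-1/3}$. With barriers $\ell^\psi$, this leads heuristically to $\delta h^2\sim(\ln t)^{1/\psi}$. The value of $\psi$ has been disputed: Ref. [4] supports $1/3$, simulations gave $0.49$ [6], and Monthus and Garel conjectured $1/2$ [7]. The rigorous work known to us concerns statics, namely the exponents [8], localization [9], near ground states [10] and coalescence [11].

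In this Letter we derive the distribution of the displacement from the master equation. We first show that an active loop of width $r$ occurs with probability $r^{-1/2}$. We then show that such loops close within a length $r^{3/2}$ and flip within a time $\exp(r^{1/2})$. Finally we combine these facts for the full line.

***The lattice model:*** The line is a path $h(0),\dots,h(L)$ with $L$ even, $|h(x+1)-h(x)|=1$ and $h(0)=h(L)=0$. We use the coordinate $y(x)=[h(x)+x]/2$, whose steps are 0 or 1. Each site carries an independent Boltzmann weight $w(x,y)$ with the law of $1/G_\alpha$, where $G_\alpha$ is a Gamma variable of arbitrary fixed shape $\alpha>0$.

The equilibrium measure is $\pi(\gamma)\propto\prod_x w(x,y(x))$, and $\pi_x$ is its marginal at $x$. A path $\gamma$ jumps to a path $\gamma'$ that differs at one point at rate $[\pi(\gamma')/\pi(\gamma)]^{1/2}$. The initial path is drawn from $\pi$. This is the model of EKM, except that their potential was uniformly distributed.

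Let $D_t$ be the absolute change of $y(x_c)$, $x_c=L/2$, between times $0$ and $t$, so that $\delta h^2(t)=4\,\mathbb E D_t^2$. The symbols $\mathbb P$ and $\mathbb E$ include the disorder average. Put
$$\lambda=\ln L,\qquad \rho=\min\{(\ln t)^2,L^{2/3}\}.$$
A quantity is *negligible* if it is $O(L^{-K})$ for every $K$, uniformly in the other parameters.

Our result is that there is a constant $C_0$ such that, for all large $L$ and all $e\le t\le\infty$,
$$\lambda^{-C_0}r^{-1/2}\le\mathbb P(D_t\ge r)\le\lambda^{C_0}r^{-1/2}\qquad(1\le r\le\lambda^{-C_0}\rho), \tag{2}$$
$$\mathbb P(D_t>\lambda^{C_0}\rho)\ \text{ is negligible.} \tag{3}$$
The upper bound in (2) holds for all $r\ge1$. Integration gives $\mathbb E D_t^p=\lambda^{O(1)}\rho^{\,p-1/2}$ for each $p>1/2$, provided $\ln t\ge\lambda^{C_0}$. In particular,
$$\delta h^2(t)=\lambda^{O(1)}\min\{(\ln t)^3,\,L\}. \tag{4}$$
Here $\lambda^{O(1)}$ is a factor bounded above and below by fixed powers of $\lambda$.

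Below, $c$ and $C$ are positive constants depending only on $\alpha$. Powers of $\lambda$ are not optimized, and rounding to integers is implicit. We discard negligible events of the disorder, and in particular assume $|\ln w|\le\lambda^2$ throughout $[0,L]^2$. This is harmless, since every quantity that we average has a second moment polynomial in $L$.

***Free energy profiles:*** Let $Z_{x,x'}(u,v)$ be the partition function from $(x,u)$ to $(x',v)$, without the first weight. Define the profile and its increments by
$$z(y)=\ln[w(0,0)Z_{0,n}(0,y)],\qquad d_y=z(y+1)-z(y).$$
By symmetry and a union bound, the estimates below hold simultaneously for forward and backward profiles from all points of $[0,L]^2$.

We need two properties of $z$. The first is a comparison with random walks, of the kind used in Ref. [12]. Let $d^a_y$ be independent copies of $\ln G_{\alpha-a}-\ln G_a$, with the two Gamma variables independent. Let $\Psi$ be the digamma function. For $s\in[1/4,3/4]$ define $a(s)$ by $s\Psi'(a)=(1-s)\Psi'(\alpha-a)$. The mean $\bar d(s)$ of $d^{a(s)}_y$ is smooth, with $\bar d\,'<0$ and $\bar d(1/2)=0$.

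Let $\lambda^4\le n\le L$, $y_0=sn$ and $\eta=\lambda n^{-1/3}$. There is a coupling such that, outside a negligible event,
$$d_y\le d_y^{a(s)-5\eta}+L^{-1}\ \ (y\ge y_0),\qquad d_y\ge d_y^{a(s)+5\eta}-L^{-1}\ \ (y<y_0). \tag{5}$$

We prove this by the generating function method of Ref. [13]. In the coordinates $(i,j)=(y,x-y)$, add a row $j=-1$ of weights $1/G_a$ and a column $i=-1$ of weights $1/G_{\alpha-b}$. Let $Z^{a,b}$ be the partition function from the corner $(-1,-1)$, of weight 1, to $(i,j)$.

We use Seppäläinen's Burke property [8, Theorem 3.3]: the ratios of $Z^{a,a}$ across the edges of any down-right path are independent, with law $1/G_a$ on horizontal edges and $1/G_{\alpha-a}$ on vertical edges. In particular, the increments of $\ln Z^{a,a}$ along $x=n$ form a sequence $d^a$.

Factor $Z^{a,b}$ into its value at $(i,-1)$ and the remaining ratio. Raised to the power $a-b$, the first factor changes the shape of the row weights from $a$ to $b$. The Burke property then gives
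$$\ln\mathbb E\,(Z^{a,b})^{a-b}=\int_b^aM,\qquad M(v)=-(i+1)\Psi(v)-(j+1)\Psi(\alpha-v).$$
Take $a=a(s)-5\eta$, $b=a+2\eta$, and an endpoint with $x=n$, $y\ge y_0$. Then $M'\le-cn\eta$ on $[a,a+4\eta]$.

Let $q$ be the fraction of $Z^{a,a}$ carried by paths that start along the column. It grows with the column weights, and these paths do not see the row. Hence $q\le Z^{b+2\eta,b}/Z^{a,b}$ in a monotone coupling, and the Cauchy–Schwarz inequality gives
$$\mathbb E q^\eta\le\exp\tfrac12\Big(\int_b^{b+2\eta}M-\int_a^bM\Big)\le e^{-c\lambda^3}.$$
So $q\le L^{-2}$ outside a negligible event.

The other paths enter the bulk at points $(k,0)$ with $k\ge0$. Exchanging the tails of two crossing paths shows that $d_y$ can only increase when the starting point moves from $(0,0)$ to $(k,0)$. Therefore $d_y\le d_y^a-\ln(1-q)$. Exchanging $i$ and $j$ gives the other half of (5).

By (5) and Bernstein's inequality, outside a negligible event,
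$$z(y')-z(y)\le(y'-y)[\bar d(s)+C\eta]+\lambda^2\sqrt{y'-y}\qquad(y_0\le y<y'), \tag{6}$$
and the corresponding lower bound holds for $y<y'\le y_0$.

Put $\Lambda=\lambda^3L^{2/3}$, $\mathcal C_x=\{y:|y-x/2|\le\Lambda\}$ and $\phi(d)=\frac\alpha2\tanh(d/2)$. The function $\phi$ is increasing and Lipschitz, and $\mathbb E\phi(d^a_y)=\alpha/2-a$. For $n\ge L/4$, apply (5) with $y_0=n/2\mp4\Lambda$. For every interval $I$ within $3\Lambda$ of $n/2$, this gives
$$\Big|\sum_{y\in I}d_y\Big|\le\lambda^5|I|^{1/2},\qquad\Big|\sum_{y\in I}\phi(d_y)\Big|\le\lambda^5|I|^{1/2}. \tag{7}$$

The bound (6) also controls the shape of the line. Fix two ends a distance $n\ge\lambda^7$ apart, with chord slope in $[0.4,0.6]$. The log-probability of the midpoint is the sum of a forward and a backward profile, up to a constant and a term $\ln w$.

Take a site at distance $\delta\ge\lambda^2n^{2/3}$ from the chord. Apply (6) to both profiles between this site and the one at distance $\min(\delta/2,n/100)$. Since $\bar d\,'<0$, the log-probability drops by at least
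$$c\delta^2/n-C\lambda\delta n^{-1/3}-C\lambda^2\sqrt\delta\ \ge\ c\delta^2/2n.$$
If also $\delta\le n/100$, then (6) shows that it varies by at most $C\delta^2/n$ among the sites within $\delta$ of the chord. Each of these sites therefore has probability at least $e^{-C\delta^2/n}$.

Now bisect repeatedly, down to length $\lambda^7$. A bisection at length $n'$ changes the slope by at most $C\lambda^2n'^{-1/3}$. Any interval is a union of at most two bisection intervals from each generation and two short ends. Hence, for ends with chord slope $s\in[0.45,0.55]$, with thermal probability at least $1-e^{-\lambda^3}$,
$$|y(x')-y(x)-s(x'-x)|\le C\lambda^2|x'-x|^{2/3}+C\lambda^7\quad\text{for all }x,x'. \tag{8}$$
In particular, $\pi_x$ gives negligible mass to the complement of $\mathcal C_x$.

The second property is a form of the Gibbs property of Ref. [14]. The density of $z=(z_0,\dots,z_n)$ is $\mathcal R_n\Phi_n$, where
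$$\mathcal R_n(z)=\prod_{y=0}^ne^{-\alpha z_y}\prod_{y=0}^{n-1}\big(e^{-z_y}+e^{-z_{y+1}}\big)^{-\alpha}$$
and $\Phi_n$ is nondecreasing in every coordinate.

For $n=0$ this holds with $\Phi_0\propto\exp(-e^{-z_0})$. The next profile is $z'_y=\ln(e^{z_{y-1}}+e^{z_y})+\ln w(n+1,y)$, with $z_{-1}=z_{n+1}=-\infty$. Put $T_y=e^{-z'_y}+e^{-z'_{y+1}}$. The product of $\mathcal R_n(z)$ and the transition density is proportional to
$$e^{-\alpha\sum_y z'_y}\prod_{y=0}^n\exp(\alpha z_y-T_ye^{z_y}).$$
Substituting $e^{z_y}=G^{(y)}/T_y$, with independent Gamma variables $G^{(y)}$ of shape $\alpha$, gives
$$\Phi_{n+1}(z')\propto\mathbb E\,\Phi_n\big((\ln G^{(y)}-\ln T_y)_y\big).$$
This is nondecreasing in $z'$, which completes the induction.

Let $V_y\ge0$ be smooth functions of $z$ which, with their derivatives, grow at most polynomially, and let $V_0=V_n=0$. They may also depend on variables independent of $z$. Monotonicity of $\Phi_n$ gives, for $\epsilon>0$ and the unit vector $e_y$,
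$$\mathbb EV_y(z-\epsilon e_y)\ge\mathbb E\big[V_y(z)\,\mathcal R_n(z+\epsilon e_y)/\mathcal R_n(z)\big].$$
Differentiate at $\epsilon=0$, use $\partial\ln\mathcal R_n/\partial z_y=\phi(d_y)-\phi(d_{y-1})$, and sum over $y$. The result is a one-sided integration by parts:
$$\mathbb E\sum_y\frac{\partial V_y}{\partial z_y}\le\mathbb E\sum_y(V_{y+1}-V_y)\,\phi(d_y). \tag{9}$$

***Single loop statistics:*** Let $\gamma^1,\gamma^2$ be replicas, that is, independent samples from $\pi$ in the same disorder, with centers $y^1,y^2$. Where they differ, they enclose a thermally active loop. We show that $S(r)=\mathbb E\min(|y^1-y^2|,r)$ satisfies
$$S(r)\le\lambda^6\sqrt r\ \ (r\ge1),\qquad S(r)\ge\lambda^{-10}\sqrt r\ \ (\lambda^{20}\le r\le\lambda^{-28}L^{2/3}). \tag{10}$$

Fix a slice $x\in[L/2,3L/4]$, with profile $z$, and let $r\le\Lambda$. Let $U$ and $0\le\chi\le1$ be random functions of $y$, jointly independent of $z$. Let $p\propto e^{z+U}$ be a probability on $\mathcal C_x$. For $U=\ln Z_{x,L}(\cdot,L/2)$, it is $\pi_x$ conditioned on $\mathcal C_x$.

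Put $k(y)=(r-|y|)_+$ and $V_y=\sum_up(u)\chi(u)k(y-u)$. Since $\partial p(u)/\partial z_y=p(u)[\delta_{uy}-p(y)]$, Eqs. (9) and (7) give, up to a negligible error,
$$\mathbb E\sum_{u,y}p(u)p(y)\chi(u)\min(|u-y|,r)\le2\lambda^5\sqrt r\;\mathbb E\sum_up(u)\chi(u). \tag{11}$$
With $\chi=1$ this proves the upper bound in (10). For $r>\Lambda$ we use in addition that both replicas lie in $\mathcal C_x$.

The same argument shows that a third valley is much rarer than a second. Take $V_y=\sum p(u)p(u')[k(y-u)+k(y-u')]$, summed over $|u-u'|\ge2r$. The left side of (9) becomes $2\,\mathbb E\sum p(u)p(u')p(y)\min(r,|y-u|,|y-u'|)$. So three replicas are pairwise $2r$ apart with probability at most $\lambda^{12}/r$.

Next we show that, for any $B\ge1$, with probability at least $1-C\lambda^6/B$,
$$\min\{\pi_x(y),\pi_x(y')\}\le e^{-|y-y'|^{1/2}/B}\quad\text{for all distinct }y,y'\in\mathcal C_x. \tag{12}$$
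Fix a distance $\delta\le2\Lambda$. Let $\xi$ interpolate linearly between independent random signs on a grid of spacing $\lceil\delta/4\rceil$, and put $F(s)=\ln\sum_yp(y)e^{s\xi(y)}$. Then $F''$ is the variance of $\xi$ under the tilted measure. Applying (11) with $U+s\xi$ in place of $U$ gives $\mathbb EF''\le C\lambda^5\delta^{-1/2}$. Thus, for $g>0$, the nonnegative quantity $F(2g)+F(-2g)$ has mean at most $C\lambda^5g^2\delta^{-1/2}$.

Suppose that two sites at distance at least $\delta$ both have $p\ge e^{-g}$. With conditional probability at least $1/16$, $\xi$ equals $1$ at one and $-1$ at the other, and then $F(2g)+F(-2g)\ge2g$. Such sites therefore exist with probability at most $C\lambda^5g\,\delta^{-1/2}$. Taking $g=\sqrt{2\delta}/B$ and summing over dyadic $\delta$ proves (12).

For the lower bound in (10), take $x=x_c$ and introduce the Stein kernel
$$\tau(d)=\cosh^\alpha(d/2)\int_d^\infty v\cosh^{-\alpha}(v/2)\,dv.$$
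It satisfies $0<\tau(d)\le C(1+|d|)$ and $\tau(d)\phi(d)-\tau'(d)=d$.

Let $W_u(y)$ be the sum of $\tau(d_e)$ over the edges $e$ that lie between $u$ and $y$ and within distance $r$ of $u$. By (6), $W_u(y)\le C\lambda^2\min(|u-y|,r)$. Let $\vartheta(y)$ equal 1 within $2\Lambda$ of $x_c/2$ and fall linearly to 0 at distance $3\Lambda$.

Insert $V_y=\vartheta(y)\sum_up(u)W_u(y)$ in (9). The terms $\tau\phi$ and $\tau'$ combine into increments of $z$. On the two ramps of $\vartheta$ the function $W_u$ is constant, so by (7) they contribute at most $\lambda^6rL^{-1/3}$. We obtain
$$\mathbb E\sum_{u,y}p(u)p(y)W_u(y)\ge\mathbb E\sum_up(u)\,[2z(u)-z(u+r)-z(u-r)]-\lambda^6rL^{-1/3}.$$

Reflection about $x_c$ preserves $p$ and exchanges $z$ with the backward profile $z^*$. Moreover $\ln\pi_{x_c}=z+z^*-\ln w+\text{const}$. We may therefore replace $z$ on the right by $\frac12\ln\pi_{x_c}$, with an error $O(\lambda^2)$.

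The term at $u$ is then at least $-C\lambda$, by the bound on the entropy, and the terms at $u\pm r$ are nonnegative. Except with negligible probability, $\pi_{x_c}(u)\ge e^{-\lambda^2}$ and $u+r\in\mathcal C_{x_c}$. So (12) with $B=\lambda^7$ gives $-\ln\pi_{x_c}(u+r)\ge\lambda^{-7}\sqrt r$ with probability at least $1/2$. In the stated range of $r$ this term dominates all the errors. Hence $C\lambda^2S(r)\ge c\lambda^{-7}\sqrt r$, which proves (10).

***Loop lengths:*** An active loop can flip locally only if it closes, so we must exclude long thin loops. Let $R\ge1$ and $\lambda^{200}R^{3/2}\le\ell\le L/4$. Consider independent lines from $(x_c,u)$ and $(x_c,u')$ to the right end. Let $\chi(u)$ be the maximum, over $|u'-u|\le R$, of the thermal probability that they do not meet in $[x_c,x_c+\ell]$. This function depends only on the weights to the right of $x_c$. We claim that
$$\mathbb E\sum_up(u)\chi(u)\le\lambda^{-17}. \tag{13}$$

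Draw $u$ from $\pi_{x_c}$ and let $u'$ be the maximizer. Put $n=\lambda^{195}R^{3/2}$, $N=\lambda^2$ and $x_i=x_c+in$ for $0\le i\le N$. Let $u_i,u_i'$ be the positions of the two lines at $x_i$, and $r_i=|u_i-u_i'|$. Let $Q_i$ be the transition kernel of the line from $x_i$ to $x_{i+1}$.

Except with negligible probability, the following hold for all $i$.

1. Both lines lie in $\mathcal C_{x_i}$, and their increments over a block differ from $n/2$ by at most $\lambda^3n^{2/3}$. This follows from (8).
2. The numbers $\pi_{x_i}(u_i)$, $Q_i(u_i,u_{i+1})$ and $Q_i(u_i',u_{i+1}')$ are at least $e^{-\lambda^2}$. So is the probability of going from $u'$ to $u_i'$.
3. We have $\pi_{x_i}(u_i')\ge e^{-\lambda^6\sqrt R}$. This follows from item 2 and from (7) at $x_c$.

Assume also (12) with $B=\lambda^{26}$ at every $x_i$, which fails with probability at most $C\lambda^{-18}$. Then $r_i\le\lambda^{64}R$.

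For intervals $I=[a,a']$ and $J=[b,b']$, and the partition function $Z$ of block $i$, define
$$\Delta_i(I,J)=\ln\frac{Z(a,b)\,Z(a',b')}{Z(a,b')\,Z(a',b)}.$$
By exchange of tails, independent lines $a\to b$ and $a'\to b'$ avoid each other with probability $1-e^{-\Delta_i}$ (see Ref. [15]). Thus $\Delta_i$ is nonnegative, and it is additive in each interval.

If our two lines do not meet, they keep their order. Let $\Delta_i^*$ be the value of $\Delta_i$ at their endpoints. The ratio defining it is unchanged when $Z$ is replaced by $Q_i$, so
$$e^{-\Delta_i^*}\le e^{2\lambda^2}Q_i(u_i,u'_{i+1})\le e^{3\lambda^2}\pi_{x_{i+1}}(u'_{i+1}).$$
With (12) and item 2, this gives $\Delta_i^*\ge\sqrt{r_{i+1}}/B-3\lambda^2$. Treating $\sqrt{r_{i+1}}\le6\lambda^2B$ and the opposite case separately, we find
$$1-e^{-\Delta_i^*}\le6\lambda^{28}\,\Delta_i^*\,r_{i+1}^{-1/2}.$$

Enclose $u_i,u_i'$ in an interval $I_i=[j2^k,(j+2)2^k]$ of length less than $4r_i$. Given the positions at all the $x_i$, the pieces of the lines are independent. The probability of no meeting, on the above events, is therefore at most
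$$\sum_{I_0,\dots,I_N}\ \prod_{i<N}12\lambda^{28}\,\Delta_i(I_i,I_{i+1})\,|I_{i+1}|^{-1/2}. \tag{14}$$
The sum runs over all chains of such intervals with $I_0$ meeting $\mathcal C_{x_c}$, $|I_i|\le4\lambda^{64}R$, and $I_{i+1}$ within $2\lambda^3n^{2/3}$ of $I_i+n/2$.

By (5), $|\mathbb Ed_y|\le C\lambda^3n^{-1/3}$ for $|y-n/2|\le3\lambda^3n^{2/3}$. By translation invariance, $\mathbb E\Delta_i(I,J)$ is a difference of two sums of $|I|$ such means. Intervals of a given length cover each edge at most twice, so additivity gives
$$\sum_{I_{i+1}\text{ of given length}}\mathbb E\Delta_i(I_i,I_{i+1})\le C\lambda^3|I_i|\,n^{-1/3}.$$

Different blocks are independent, and each length takes at most $2\lambda$ values. Also $\prod_{i<N}|I_i||I_{i+1}|^{-1/2}\le L\,(4\lambda^{64}R)^{N/2}$. The mean of (14) is thus at most
$$L^3\big(C\lambda^{64}\sqrt R\,n^{-1/3}\big)^N=L^3(C/\lambda)^N,$$
which is negligible. This proves (13).

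Now take $r$ in the range of the lower bound in (10), $R=\lambda^{36}r$, and $\ell$ as above. Let $\mathcal G$ be the event that the replicas meet both in $[x_c-\ell,x_c]$ and in $[x_c,x_c+\ell]$. Pairs with $|y^1-y^2|>R$ contribute at most $rS(R)/R\le\lambda^{-12}\sqrt r$ to $S(r)$. By (11), (13) and reflection, the remaining pairs outside $\mathcal G$ contribute at most $5\lambda^{-12}\sqrt r$. Hence
$$\mathbb E\big[\min(|y^1-y^2|,r);\,\mathcal G\big]\ge\tfrac12\lambda^{-10}\sqrt r. \tag{15}$$

***Loop barriers:*** We bound the relaxation time of a segment by bisection. Ref. [4] used this idea for energies. Here it is applied to free energies through a decomposition of the Markov chain, as in Ref. [16].

Let $n_0$ be the power of two in $[\lambda^{10},2\lambda^{10})$. Call a segment whose length $n\ge n_0$ is a power of two *admissible* if its increment differs from $n/2$ by at most $\lambda^3n^{2/3}$. For admissible ends, let $\Omega$ be the set of paths for which all bisection intervals down to length $n_0$ are admissible. By (8), and since $2^{-1/3}<0.9$, all proper bisection intervals obey the bound with an extra factor $0.9$, except with thermal probability $e^{-\lambda^3}$.

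Let $\nu$ be the equilibrium measure of the segment conditioned on $\Omega$. Its Dirichlet form is
$$\mathcal E_\nu(f)=\sum_{\{\gamma,\gamma'\}}\sqrt{\nu(\gamma)\nu(\gamma')}\,[f(\gamma)-f(\gamma')]^2,$$
summed over flips within $\Omega$. Let $\mathcal T(n)\ge1$ be the least constant such that $\mathrm{Var}_\nu f\le\mathcal T(n)\,\mathcal E_\nu(f)$ for all admissible segments of length $n$. We claim that
$$\ln\mathcal T(n)\le\lambda^{10}n^{1/3}. \tag{16}$$

For $n=n_0$ there are at most $2^n$ paths. They are connected by flips, and each has probability at least $2^{-n}e^{-2n\lambda^2}$. So $\ln\mathcal T(n_0)\le C\lambda^{12}$.

For larger $n$, condition on the midpoint $m$, which ranges over an interval. The two halves are then independent measures of the same type. With $\mathcal T'=\mathcal T(n/2)$, tensorization gives
$$\sum_m\nu(m)\,\mathrm{Var}(f\mid m)\le\mathcal T'\mathcal E_\nu(f).$$

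For allowed values $m$ and $m+1$, let $A_m$ be the set of paths in $\Omega$ whose midpoint can flip from $m$ to $m+1$ without leaving $\Omega$. Let $A_m'$ be its image under the flip. Before conditioning on $\Omega$, the site $m$ has probability at least $e^{-C\lambda^6n^{1/3}}$, by the midpoint estimate following (7). Given $m$, the two adjacent steps needed for the flip have probability at least $e^{-C\lambda^2}$, by (6). This far exceeds the probability $2e^{-\lambda^3}$ of violating the $0.9$ margin in either half. Hence
$$\nu(A_m),\ \nu(A_m')\ \ge\ \kappa=e^{-C\lambda^6n^{1/3}}.$$

Let $\bar f(E)$ denote the mean of $f$ given $E$. By Jensen's inequality,
$$[\bar f(A_m)-\bar f(m)]^2\le\nu(m)\,\mathrm{Var}(f\mid m)/\kappa\le\mathcal T'\mathcal E_\nu(f)/\kappa,$$
and likewise for $A_m'$ and $m+1$. The flip multiplies all weights in $A_m$ by the same factor, so $[\bar f(A_m)-\bar f(A'_m)]^2\le\mathcal E_\nu(f)/\kappa$.

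Together these give $[\bar f(m+1)-\bar f(m)]^2\le9\mathcal T'\mathcal E_\nu(f)/\kappa$. Adding the variance of $\bar f(m)$ to the mean conditional variance, we get $\mathcal T(n)\le10n^2\mathcal T(n/2)/\kappa$. Iteration proves (16).

***Full interface dynamics:*** Fix the disorder. Let $P_t$ be the semigroup, $\mathcal E$ the Dirichlet form of the whole line, and $\mathcal D_t(f)=2(f,(1-P_t)f)_\pi$ the mean of $[f(\gamma_t)-f(\gamma_0)]^2$. The spectral theorem gives
$$\mathcal D_t(f)\le2\,\mathrm{Var}_\pi f,\qquad\|f-P_tf\|^2\le\tfrac12\mathcal D_t(f),\qquad t\,\mathcal E(P_tf)\le\tfrac12\mathcal D_t(f). \tag{17}$$

Let $f_j$ be the indicator of $[j,j+r)$, evaluated at the center. Then $\sum_j[f_j(y)-f_j(y')]^2=2\min(|y-y'|,r)$. Put $S_t(r)=\mathbb E\min(D_t,r)$. The first inequality in (17) gives
$$S_t(r)\le S(r)\le\lambda^6\sqrt r,$$
and Markov's inequality gives the upper bound in (2).

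For the lower bound, let $\lambda^{20}\le r\le\lambda^{-190}\rho$, and let $\ell$ be the least power of two above $\lambda^{254}r^{3/2}$. Then (15) applies, and $\mathcal T(2\ell)\le t$ by (16).

Group the paths into classes $\mathcal B$. A class fixes the path outside the window $(x_c-\ell,x_c+\ell)$, with admissible ends, and lets the inside range over $\Omega$. By (8), the paths in no class have negligible mass. The classes are disjoint, so writing $f=(f-P_tf)+P_tf$ gives
$$\sum_{\mathcal B}\pi(\mathcal B)\,\mathrm{Var}_{\mathcal B}f\le2\|f-P_tf\|^2+2t\,\mathcal E(P_tf)\le2\mathcal D_t(f).$$

On $\mathcal G$, exchange the two arms of the loop through the center, between the nearest meeting points. Off $\mathcal G$, do nothing. This map is a weight-preserving involution on pairs of replicas. The image $\tilde\gamma$ of $\gamma^1$ therefore has law $\pi$. It agrees with $\gamma^1$ outside the window, and on $\mathcal G$ its center is $y^2$.

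If $\gamma^1$ and $\tilde\gamma$ both lie in classes, they lie in the same one. Comparing each with the mean of $f$ over that class bounds the mean of $[f(\gamma^1)-f(\tilde\gamma)]^2$ on this event by $8\mathcal D_t(f)$. Sum over the $f_j$ and average over the disorder. The left side of (15) is then at most $8S_t(r)$ plus a negligible term, so
$$S_t(r)\ge\lambda^{-11}\sqrt r\qquad(\lambda^{20}\le r\le\lambda^{-190}\rho).$$

Finally, take any $r\ge1$ such that $r'=\lambda^{36}r$ lies in this range. Then
$$r'\,\mathbb P(D_t\ge r)\ge S_t(r')-S_t(r)\ge(\lambda^7-\lambda^6)\sqrt r,$$
which is the lower bound in (2).

It remains to prove (3). We use the observation of Ref. [5] that the center must pass through every intermediate height. It flips at rate at most $e^{\lambda^2}$. By stationarity, it visits a site $y$ during $[0,t]$ with probability at most $\pi_{x_c}(y)(1+te^{\lambda^2})$. Put $g=\ln t+\lambda^3$. Except with negligible probability, the center visits no site with $\pi_{x_c}\le e^{-g}$.

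Let $k=(g+1)^2$. If $k>\lambda^{-7}L^{2/3}$, then (8) already gives $D_t\le2\Lambda\le\lambda^{17}\rho$.

Otherwise, consider $\lambda^2$ consecutive intervals of length $k$ in $\mathcal C_{x_c}$. Write $\ln\pi_{x_c}=z+U+\text{const}$, and condition on $U$, which is independent of $z$. Suppose that $U$ has a nonpositive increment on at least half of the intervals; the other case is symmetric.

The upper random walk in (5) has drift $O(\lambda^3L^{-1/3})$, which amounts to $o(\sqrt k)$ over one interval. By the Berry–Esseen theorem, it falls by $\sqrt k$ on each interval with probability at least $c$, independently. Except with probability $e^{-c\lambda^2}$, it does so on one of the selected intervals, and there $\ln\pi_{x_c}$ falls by at least $g$.

A union bound now shows that every stretch of length $\lambda^2k$ in $\mathcal C_{x_c}$ contains a site that the center does not visit. By (8) the center starts well inside $\mathcal C_{x_c}$, so $D_t\le\lambda^2k\le C\lambda^8\rho$. This proves (3). All bounds are uniform in $t$, and so they extend to $t=\infty$.

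***Comparison with the loop model:*** Set $\ln t=L^\epsilon$ with $0<\epsilon<1/3$. Equation (4) gives
$$\delta h^2(t)/\delta h^2(\infty)=L^{3\epsilon-1+o(1)},$$
whereas (1) gives $L^{4\epsilon-4/3}$. The saturation value is $L^{1+o(1)}$, in agreement with the tilt symmetry argument of Ref. [5], and not $L^{4/3}$.

The difference comes from the counting of loops. The EKM formula lets a loop of each size $\ell$ contribute its full squared width $\ell^{4/3}$. By (10), a loop of that width is active only with probability $\ell^{-1/3}$, so its mean contribution is $\ell$. At the level of exponents, the weight $4u^3$ in (1) must be replaced by $3u^2$.

The barrier scaling adopted by EKM is confirmed, since the cutoff $r=(\ln t)^2$ corresponds to $\ln t=\ell^{1/3}$. The value $\psi=1/2$ would give $\delta h^2\sim(\ln t)^2$, and it is excluded for the equilibrium dynamics of this model.

In conclusion, we have obtained the equilibrium displacement distribution of a pinned line from its microscopic dynamics, from times $\exp[(\ln L)^{C_0}]$ to saturation. The motion is dominated by rare active loops, and its mean square grows as $(\ln t)^3$. The proof is specific to log-gamma disorder and loses powers of $\ln L$. It does not determine amplitudes, the shape of the crossover at $\ln t\sim L^{1/3}$, or whether different loops flip independently.
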